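\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\med}{med}

\title{Measurable Factors of Strongly Ergodic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a regular bipartite Borel graph has a measurable perfect matching whenever it is strongly ergodic. For regular graphs, this removes both the spectral gap and the invariance of the measure from the matching theorem of Lyons and Nazarov. We also obtain measurable forms of the Birkhoff--von Neumann and integral flow theorems for strongly ergodic graphs, and a measurable Hall theorem which requires no rate of expansion.
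\end{abstract}

\maketitle

\section{Introduction}

Let $k$ assign a natural number to each vertex of a locally finite graph $G$. A \textbf{fractional $k$-matching} gives the edges weights in $[0,1]$ whose total at each vertex $x$ is $k(x)$. It is a \textbf{$k$-factor} if all the weights are $0$ or $1$, and a $1$-factor is a \textbf{perfect matching}. In a finite bipartite graph, every fractional $k$-matching is a convex combination of $k$-factors. This principle contains K\H{o}nig's theorem on regular graphs \cite{konig}, the Birkhoff--von Neumann theorem \cite{birkhoff}, and the integral flow theorem.

We consider its measurable counterpart. A \textbf{Borel graph} on a standard Borel space $X$ is a symmetric irreflexive Borel set $G\subseteq X^2$. We equip $X$ with a Borel probability measure $\mu$ which is \textbf{quasi-invariant}, meaning that the neighbors of a null set form a null set. If every Borel bijection which preserves each component also preserves $\mu$, then $\mu$ is \textbf{invariant} and $G$ is \textbf{pmp}. Some further hypothesis is needed even for regular bipartite pmp graphs. Laczkovich \cite{laczkovich} found one of degree $2$ with no measurable perfect matching, and Conley and Kechris \cite{conley.kechris} did so in all even degrees. Answering a question of Kechris and Marks \cite{kechris.marks}, Kun \cite{kun} found acyclic examples in every degree $d\geq 3$.

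Most positive results rest on either hyperfiniteness or expansion. In the hyperfinite pmp case, Bowen, Kun, and Sabok \cite{bks} found measurable perfect matchings in regular bipartite graphs which are one-ended or have odd degree. Bowen, Conley, and Weilacher \cite{bcw} extended the odd degree result to arbitrary measures.

Beyond hyperfiniteness, the basic tool is the theorem of Lyons and Nazarov \cite{lyons.nazarov} (see also \cite[Theorem 9.1]{pikhurko}). It applies to bipartite pmp graphs in which the neighborhood $N(A)$ of every set $A$ in one side, up to a certain size, satisfies $\mu(N(A))\geq(1+\varepsilon)\mu(A)$. For regular graphs this is a spectral gap condition. Expansion has since been used to obtain matchings in non-bipartite graphs \cite{csoka.lippner}, equidecompositions \cite{gmp}, and balanced orientations \cite{thornton}, and it has been given a matroidal form in \cite{bis}.

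The argument of Lyons and Nazarov flips augmenting paths. It needs the rate of expansion to bound their lengths, and it needs invariance to bound the measure which they occupy. Bernshteyn, Bowen, and Weilacher \cite[Section 1.2]{bbw} point out that the argument breaks down for non-invariant measures. They found a replacement for unbalanced graphs, where the degrees on one side exceed those on the other and only the first side is to be covered. For perfect matchings, this leaves open whether either the rate or the invariance is really needed. We show that neither is.

Let $M$ be the measure on $G$ given by $M(D)=\int|\{y:(x,y)\in D\}|\,d\mu(x)$. An \textbf{edge measure} is a finite measure $m$ on $G$ with the same null sets as $M$. Write $\partial A$ for the set of pairs in $G$ with exactly one entry in $A$. The graph $G$ is \textbf{strongly ergodic} if, for every sequence of Borel sets $A_n$,
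\[
m(\partial A_n)\to 0\quad\text{implies}\quad \mu(A_n)(1-\mu(A_n))\to 0.
\]
This is the usual notion from ergodic theory \cite{schmidt,jones.schmidt}. Unlike expansion, it depends only on the components of $G$ and the null sets of $\mu$.

\begin{theorem}\label{th:main}
Let $G$ be a locally finite bipartite Borel graph on $X$ which is strongly ergodic with respect to a quasi-invariant Borel probability measure $\mu$. Let $k:X\to\omega$ be Borel, and suppose that $G$ has a Borel fractional $k$-matching with all values in $(0,1)$.
\begin{itemize}
\item There is a Borel $k$-factor of $G$ on an invariant conull Borel set.
\item Every Borel fractional $k$-matching of $G$ is a limit, in edge measure, of convex combinations of such $k$-factors.
\end{itemize}
\end{theorem}

We call these $k$-factors \textbf{measurable}. The degrees of $G$ need not be bounded, and its bipartition need not be Borel.

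The theorem applies to any such graph whose components are the orbits of a strongly ergodic action. Examples include ergodic pmp actions of Kazhdan groups, Bernoulli shifts of non-amenable groups, the translation actions on simple Lie groups in \cite{bisg}, and the actions with no equivalent $\sigma$-finite invariant measure in \cite{hmv}. It goes beyond expansion already for regular pmp graphs. For instance, take a $d$-regular bipartite pmp expander and replace each edge $e$ by a chain of $n(e)$ copies of $K_{d,d}$ minus an edge, where $n$ is integrable and essentially unbounded. The new graph is still regular and strongly ergodic, but the long chains destroy expansion. On the other hand, Laczkovich's example shows that ergodicity alone is not enough.

The proof uses no augmenting paths. As in \cite{bks,bcw}, we pass to a fractional matching whose non-integral edges form a forest with no leaves. Kun's example shows that it may be impossible to finish the rounding inside this forest. The new point is that the forest always carries perturbations of a fixed size whose errors at the vertices lie below \emph{any} prescribed positive function. Strong ergodicity provides a positive function below which errors can be repaired using all of $G$. Together, these facts force every strongly exposed fractional matching to be integral.

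A \textbf{flow} is an antisymmetric function $\varphi:G\to\mathbb R$, and its \textbf{divergence} at $x$ is $\sum_y\varphi(x,y)$.

\begin{cor}\label{cor:regular}
Let $G$ be a locally finite Borel graph which is strongly ergodic with respect to a quasi-invariant Borel probability measure.
\begin{itemize}
\item If $G$ is bipartite and $d$-regular, then it has a measurable $k$-factor for every integer $0\leq k\leq d$.
\item A Borel flow on $G$ with integer divergence and no integer values can be measurably rounded up or down on each edge without changing its divergence.
\item If all degrees are even, then $G$ has a measurable orientation with equal in- and out-degree at almost every vertex.
\end{itemize}
\end{cor}

\begin{proof}
For the first statement with $0<k<d$, use the constant $k/d$ in Theorem \ref{th:main}. For the second, subdivide every edge once, put the image of an edge measure on the new vertices, and normalize. The resulting graph is bipartite and strongly ergodic. Give the edge from $x$ to the new vertex $\{x,y\}$ the fractional part of $\varphi(x,y)$. These weights have integer totals at the old vertices and total $1$ at the new ones, and a factor with the same totals is a rounding of $\varphi$. For the third statement, round any Borel flow with values $\pm\frac12$. The change is a flow with values $\pm\frac12$ and divergence zero, and its signs give the orientation.
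\end{proof}

In the pmp case the hypotheses can be phrased through Hall's condition alone. The next statement, proved in Section \ref{sec:hall}, replaces the linear expansion of Lyons and Nazarov by a surplus which may decay arbitrarily fast on small sets.

\begin{cor}\label{cor:hall}
Let $G$ be a pmp graph of bounded degree on an atomless space $(X,\mu)$, with a Borel bipartition into two sets of measure $\frac12$. Suppose that for every $\eta>0$ there is $\varepsilon>0$ such that
\[
\mu(N(A))\geq\mu(A)+\varepsilon
\]
for all Borel sets $A$ in one side with $\eta\leq\mu(A)\leq\frac12-\eta$. Then $G$ has a measurable perfect matching.
\end{cor}

Strong ergodicity is not necessary for a perfect matching, as the one-ended graphs in \cite{bks} show. We do not know what happens between that result and ours.

\begin{question}
Does every one-ended regular bipartite pmp graph have a measurable perfect matching?
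\end{question}

\section{The proof of Theorem \ref{th:main}}

Fix $G$, $\mu$ and $k$ as in the theorem. Subsection \ref{sec:extreme} finds a suitable forest in the support of an extreme fractional matching, Subsection \ref{sec:forest} builds the perturbations, and Subsection \ref{sec:repair} repairs their errors. Of these, only the third uses strong ergodicity. They are combined in Subsection \ref{sec:rounding}.

All sets and functions below are Borel. By quasi-invariance, every null set of vertices or edges lies within an invariant null set, and we discard such sets freely. We regard $G$ as a set of ordered pairs, and write $\bar e$ for the reversal of $e$.

\begin{definition}
A \textit{weighting} is a symmetric function $\varphi:G\to\mathbb R$. We put $\Sigma\varphi(x)=\sum_y\varphi(x,y)$. Let $K$ be the convex set of weightings $f$ with $0\leq f\leq 1$ and $\Sigma f=k$, taken modulo null sets.
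\end{definition}

\begin{definition}
The \textit{slack} of $f\in K$ is $c_f=\min(f,1-f)$. Following \cite{bks}, the \textit{support} of $f$ is the subgraph $\supp(f)=\{c_f>0\}$.
\end{definition}

The slack is the distance from $f$ to $\mathbb Z$. Since $\Sigma f$ is an integer, every edge $(x,y)$ satisfies
\begin{equation}\label{eq:triangle}
c_f(x,y)\leq\sum_{z\neq y}c_f(x,z).
\end{equation}
Thus $\supp(f)$ has no leaves, and at each of its vertices of degree two, the two edges have equal slack.

\subsection{Extreme points}\label{sec:extreme}

We need a part of the support which has no leaves and on which the slack is bounded below. We use the following known facts about a graph which is $\mu$-hyperfinite, that is, whose connectedness relation is an increasing union of finite Borel equivalence relations off a null set. First, an increasing union of such graphs is again $\mu$-hyperfinite \cite[Theorem 6.11]{kechris.miller}. Second, if a locally finite Borel forest is $\mu$-hyperfinite, then off a null set one can select one or two ends of each infinite component in a Borel way (\cite{adams}; see also \cite[Lemma 3.21]{jkl}).

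\begin{lemma}\label{lem:extreme}
Let $f$ be an extreme point of $K$ whose support is not null. Then there are $\delta>0$ and a non-null forest $T\subseteq\{c_f\geq\delta\}$ with no leaves.
\end{lemma}

\begin{proof}
Write $S=\supp(f)$ and $c=c_f$. If $\varphi$ is a weighting with $|\varphi|\leq c$ and $\Sigma\varphi=0$, then $f\pm\varphi\in K$, so $\varphi=0$ almost everywhere. We first apply this to the alternating cycles used in \cite{bks,bcw}.

\begin{claim}
Almost every component of $S$ is acyclic.
\end{claim}

\begin{proof}
By \cite[Lemma 7.3]{kechris.miller}, the cycles of $S$ can be split into countably many Borel families of vertex-disjoint cycles. Fix one family. Its cycles are even, so around each cycle $C$ we can place the values $\pm\min_C c$ alternately, using a Borel linear order to choose the signs. This gives a weighting $\varphi$ as above. Hence the union of the family is null.
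\end{proof}

So we may assume that $S$ is a forest. Let $S_n=\{c\geq 1/n\}$, and let $T_n$ be the union of the bi-infinite paths in $S_n$. Then $T_n$ has no leaves, and it is Borel by K\H{o}nig's lemma. If some $T_n$ is non-null we are done. Suppose then, after discarding a null set, that every $T_n$ is empty.

Each edge of $S_n$ now has a finite side in $S_n$. The edges with a side of size at most $j$ form a subgraph with finite components, so $S_n$ is hyperfinite. Therefore $S$ is $\mu$-hyperfinite. Its nontrivial components are infinite, and we select one or two ends in each. When two are selected, we call the path between them the \textit{axis}.

Say that $(x,y)\in S$ is \textit{descending} if no selected end lies on the side of $y$. At a non-isolated vertex on no axis, exactly one descending edge enters, and all the other edges leave as descending edges. At a vertex of an axis, no descending edge enters, and all edges outside the axis leave as descending edges.

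\begin{claim}\label{cl:branch}
At most one descending edge leaves almost every vertex.
\end{claim}

\begin{proof}
Let $b=c/(1+c)$. For a descending edge $e$ leaving $x$, let $\pi(e)$ be $b(e)$ divided by the sum of $b$ over all descending edges leaving $x$. Let $e^+$ be the descending edge entering $x$. If there is none, terms involving $e^+$ are read as $0$. Put
\[
\beta(e)=b(e)-\pi(e)b(e^+).
\]
The function $t/(1+t)$ is increasing and strictly subadditive on $(0,\infty)$. So by \eqref{eq:triangle} we have $\beta(e)\geq0$, with strict inequality if at least two descending edges leave $x$. At each such $x$, choose two of them, $e$ and $e'$, and set
\[
v(e)=-v(e')=\min(\beta(e),\beta(e'))>0.
\]
Set $v=0$ on all other descending edges.

For a descending edge $e$, let $e_0=e$ and $e_{i+1}=e_i^+$ for as long as this is defined. Let $P_i=\pi(e_0)\cdots\pi(e_{i-1})$, with $P_0=1$, and define
\[
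\varphi(e)=\varphi(\bar e)=\sum_i(-1)^iP_i\,v(e_i).
\]
Put $\varphi=0$ on the axes and outside $S$. Since
\[
P_i|v(e_i)|\leq P_i\beta(e_i)=P_ib(e_i)-P_{i+1}b(e_{i+1}),
\]
the series converges absolutely and $|\varphi|\leq b\leq c$. Moreover,
\[
\varphi(e)=v(e)-\pi(e)\varphi(e^+).
\]
Over the descending edges leaving a vertex, $v$ sums to $0$ and $\pi$ sums to $1$. Hence $\Sigma\varphi=0$. It follows that $\varphi$ vanishes almost everywhere, and by the last display so does $v$.
\end{proof}

By the claim, almost every nontrivial component of $S$ is either a bi-infinite path, or an axis with unbranched rays attached at distinct vertices. The slack is constant on each attached ray. If there are two such rays, then they and the segment joining them form a bi-infinite path on which $c$ takes finitely many values. Otherwise the component has at most one vertex of degree three, and $c$ takes finitely many values on all of it. In both cases the component meets some $T_n$, a contradiction.
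\end{proof}

\subsection{Perturbations along a forest}\label{sec:forest}

In the next lemma, the lower bound on the size of $\varphi$ does not depend on $s$.

\begin{lemma}\label{lem:forest}
Let $T\subseteq G$ be a non-null forest with no leaves, let $m$ be an edge measure, and let $s:X\to(0,1]$. There is a weighting $\varphi:G\to[-1,1]$ which vanishes outside $T$ and satisfies
\[
|\Sigma\varphi|\leq s\qquad\text{and}\qquad m(\{|\varphi|=1\})\geq m(T)/4.
\]
\end{lemma}

\begin{proof}
Order the $T$-neighbors of each vertex cyclically. Define a bijection $\sigma:T\to T$ by $\sigma(x,y)=(y,z)$, where $z$ follows $x$ among the neighbors of $y$. There are no leaves, so $z\neq x$. As $T$ is a forest, each orbit of $\sigma$ traces a bi-infinite path. In particular $e$ and $\bar e$ always lie in different orbits.

For $e=(x,y)\in T$ let $\varepsilon(e)=s(y)/\deg_T(y)\leq1$. Give each orbit the path metric $\rho$ with $\rho(e,\sigma e)=\varepsilon(e)$, and put different orbits at distance $\infty$. Let $Y$ be the union of the orbits along which $\varepsilon$ is summable in at least one direction. Outside $Y$, all $\rho$-balls are finite. In each orbit within $Y$ we can select a point: for the least $n$ such that the orbit meets $\{\varepsilon\geq1/n\}$, the intersection has a first or a last element.

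The orbit relation of a Borel bijection is an increasing union of finite Borel equivalence relations $F_j$ \cite[Theorem 6.6]{kechris.miller}. On $Y$, redefine each $F_j$ to be the whole orbit relation. Each $F_j$ still has a Borel selector. The sets
\[
A_j=\{e\in T:\text{the closed $\rho$-ball of radius $2$ about $e$ lies in }[e]_{F_j}\}
\]
increase to $T$. Fix $j$ with $m(\{e:e,\bar e\in A_j\})>m(T)/2$. Write $A=A_j$, and let $r(e)$ be the selected point of $[e]_{F_j}$.

We always have $r(e)\neq r(\bar e)$. Hence there is a finite Borel partition of $T$ such that the set
\[
D=\{e:e,\bar e\in A,\text{ and $r(e)$, $r(\bar e)$ lie in different parts}\}
\]
has measure at least $m(T)/2$. Give the parts independent uniform signs. If $e=\sigma^i r(e)$, let $\tau(e)$ be $(-1)^i$ times the sign of the part containing $r(e)$. Each $e\in D$ has $\tau(e)=\tau(\bar e)$ with probability $\frac12$. So we can fix the signs in such a way that this equality holds on a set $D'\subseteq D$ with $m(D')\geq m(T)/4$.

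Let $g(e)=\max(0,1-\rho(e,A))$ and $h=\tau g$. Note that $|g(e)-g(\sigma e)|\leq\varepsilon(e)$. We claim that
\begin{equation}\label{eq:alternate}
|h(e)+h(\sigma e)|\leq\varepsilon(e).
\end{equation}
This is immediate if $g(e)=0$. If $g(e)>0$, then $e$ and $\sigma e$ are within distance $2$ of a single point of $A$. They are therefore $F_j$-equivalent, so $\tau(\sigma e)=-\tau(e)$, and \eqref{eq:alternate} again follows.

Finally let $\varphi(e)=\frac12(h(e)+h(\bar e))$ for $e\in T$. Then $|\varphi|\leq1$, with equality on $D'$. The map $\sigma$ takes the edges of $T$ entering $y$ bijectively to those leaving $y$, so
\[
\Sigma\varphi(y)=\frac12\sum_{e\in T\text{ entering }y}\bigl(h(e)+h(\sigma e)\bigr).
\]
By \eqref{eq:alternate}, this is at most $s(y)$ in absolute value.
\end{proof}

\subsection{Repairing small errors}\label{sec:repair}

We now show that sufficiently small errors can be corrected within any prescribed capacities, subject to at most one linear condition.

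\begin{lemma}\label{lem:repair}
Let $c:G\to(0,1]$ be a weighting. There are $s:X\to(0,1]$ and $q_0:X\to\mathbb R$, with $\int s|q_0|\,d\mu<\infty$, such that the following holds. If $|u|\leq s$ and $\int uq_0\,d\mu=0$, then there is a weighting $\psi$ with $|\psi|\leq c$ and $\Sigma\psi=u$ almost everywhere.
\end{lemma}

The proof goes through the duality between flows and potentials, which is also used in \cite{lovasz,kun}. Claim \ref{cl:poincare} below is a form of the local spectral gap theorem of Marrakchi \cite{marrakchi} (see also \cite{hmv}), and we use his maximality argument. Claim \ref{cl:bounded} adapts the argument that coboundaries are closed under strong ergodicity \cite{schmidt}.

A family $\mathcal Q$ of functions is \textit{bounded in measure} if $\sup_{q\in\mathcal Q}\mu(\{|q|\geq R\})\to0$ as $R\to\infty$. We use the following fact \cite[Lemma 2.3]{bs}: if $\mathcal Q$ is a convex family of nonnegative functions which is bounded in measure, then $\sup_{q\in\mathcal Q}\int sq\,d\mu<\infty$ for some $s:X\to(0,1]$. We write $\med(p)$ for any $\mu$-median of $p$.

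\begin{proof}[Proof of Lemma \ref{lem:repair}]
We begin with a weighted Poincar\'e inequality.

\begin{claim}\label{cl:poincare}
For each edge measure $m$ there is $s_0:X\to(0,1]$ such that all $p:X\to\mathbb R$ satisfy
\[
\int s_0\,|p-\med(p)|\,d\mu\leq\int|p(x)-p(y)|\,dm(x,y).
\]
\end{claim}

\begin{proof}
Let $j\geq2$. By strong ergodicity there is $\varepsilon_j\in(0,1]$ such that $m(\partial A)\leq\varepsilon_j$ and $\mu(A)\leq\frac34$ imply $\mu(A)\leq2^{-j}$. Consider the sets $A$ with
\[
\mu(A)\leq\tfrac34\qquad\text{and}\qquad m(\partial A)\leq\varepsilon_j\mu(A).
\]
This family contains $\emptyset$ and is closed under countable increasing unions, so it has a member $A_j$ which is maximal modulo null sets. We have $\mu(A_j)\leq2^{-j}\leq\frac14$.

If $\mu(A)\leq\frac12$, then $m(\partial A)\geq\varepsilon_j\mu(A\setminus A_j)$. Otherwise $A\cup A_j$ would be a strictly larger member of the family, since $\partial(A\cup A_j)\subseteq\partial A\cup\partial A_j$. Hence the function
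\[
s_0=\sum_{j\geq2}2^{-j}\varepsilon_j1_{X\setminus A_j},
\]
which is positive almost everywhere, satisfies $\int_As_0\,d\mu\leq m(\partial A)$ whenever $\mu(A)\leq\frac12$. Apply this to $\{p>t\}$ for $t>\med(p)$ and to $\{p<t\}$ for $t<\med(p)$, and integrate over $t$.
\end{proof}

Applying the claim to $p_n-\med(p_n)$ truncated to $[-1,1]$, we see that, for convergence in measure,
\begin{equation}\label{eq:constant}
p_n(x)-p_n(y)\to0\text{ on $G$}\quad\text{implies}\quad p_n-\med(p_n)\to0\text{ on $X$}.
\end{equation}

From now on let $a(x,y)=c(x,y)/(\deg(x)+\deg(y))$, and use the edge measure $dm=a\,dM$. Note that $a$ is symmetric, $a\leq c/2$, and $\Sigma a\leq1$. For $w:G\to\mathbb R\setminus\{0\}$ and $q:X\to\mathbb R$ put
\[
D_w(q)=\int|q(x)-w(x,y)q(y)|\,dm(x,y).
\]
Call $w$ \textit{trivial} if $D_w(q_0)=0$ for some $q_0$ which is not almost everywhere zero. By ergodicity, such a $q_0$ is then almost everywhere nonzero.

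\begin{claim}\label{cl:bounded}
If $w$ is not trivial, then $\{q:D_w(q)\leq1\}$ is bounded in measure.
\end{claim}

\begin{proof}
Otherwise there are $\alpha>0$ and functions $q_n$, $n\geq2$, with $D_w(q_n)\leq1$ and $\mu(\{|q_n|\geq n\})\geq\alpha$. The functions $r_n(x,y)=q_n(x)-w(x,y)q_n(y)$ are bounded in $m$-measure. With $Q_n=\max(1,|q_n|)$, on each edge we have
\[
\frac{Q_n(x)}{Q_n(y)}\leq1+|w|+|r_n|,\qquad \frac{Q_n(y)}{Q_n(x)}\leq1+\frac{1+|r_n|}{|w|}.
\]
So \eqref{eq:constant} applies to $p_n=\log Q_n/\log n$. As $p_n\geq1$ on a set of measure at least $\alpha$, we get $\liminf\med(p_n)\geq1$, and therefore $|q_n|\to\infty$ in measure. Redefine $q_n$ to be $1$ where it vanishes, which changes it on a set of measure tending to zero. Then
\begin{equation}\label{eq:ratio}
q_n(x)/q_n(y)\to w(x,y)\quad\text{in $m$-measure}.
\end{equation}

Now apply \eqref{eq:constant} to $\log|q_n/q_{n'}|$ and to the sign of $q_n/q_{n'}$, as $n,n'\to\infty$. This gives nonzero constants $t_{n,n'}$ with $t_{n,n'}q_n/q_{n'}\to1$ in measure. Pass to a subsequence and rescale its terms one after another, so that $|q_{n+1}/q_n-1|\leq2^{-n}$ outside a set of measure $2^{-n}$. Then $q_n$ converges almost everywhere to a finite nonzero limit $q_0$. Rescaling does not affect \eqref{eq:ratio}, so $D_w(q_0)=0$, a contradiction.
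\end{proof}

\begin{claim}\label{cl:dual}
For every $w$ there are $s:X\to(0,1]$ and $q_0$, with $\int s|q_0|\,d\mu<\infty$, such that for every $q$ there is $t\in\mathbb R$ with
\[
\int s\,|q-tq_0|\,d\mu\leq D_w(q).
\]
\end{claim}

\begin{proof}
Suppose first that $w$ is trivial, and let $q_0$ witness this. With $p=q/q_0$ we have
\[
D_w(q)=\int|q_0(x)|\,|p(x)-p(y)|\,dm.
\]
Let $s_0$ be given by Claim \ref{cl:poincare} for the edge measure $\min(1,|q_0(x)|)\,dm$. Then $s=\min(1,s_0/|q_0|)$ and $t=\med(p)$ are as required.

Suppose next that $w$ is not trivial. We take $q_0=0$. By homogeneity, and since we may shrink $s$, it suffices to find $s$ such that $\int s|q|\,d\mu$ is bounded on $\mathcal Q=\{q:D_w(q)\leq1\}$. Observe that $D_{|w|}(|q|)\leq D_w(q)$.

If $|w|$ is not trivial, then the convex family $\{r\geq0:D_{|w|}(r)\leq1\}$ is bounded in measure by Claim \ref{cl:bounded}, and the fact quoted from \cite{bs} provides $s$. If $|w|$ is trivial with witness $q_1$, then the first case gives $s$ with $\int s|q_1|\,d\mu<\infty$, and numbers $t_q$, such that
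\[
\int s\,\bigl||q|-t_qq_1\bigr|\,d\mu\leq1\qquad(q\in\mathcal Q).
\]
The functions $|q|-t_qq_1$ are thus bounded in measure, and so are the functions $|q|$ by Claim \ref{cl:bounded}. Hence the numbers $t_q$ are bounded, and so are the integrals $\int s|q|\,d\mu$.
\end{proof}

By quasi-invariance there is $\Delta:G\to(0,\infty)$ such that
\begin{equation}\label{eq:flip}
\int F(y,x)\,dM(x,y)=\int F(x,y)\Delta(x,y)\,dM(x,y)
\end{equation}
for all $F\geq0$. Take $s$ and $q_0$ from Claim \ref{cl:dual} for $w=-\Delta$, and let $u$ be as in the lemma. For bounded $q$, the function $Lq(x,y)=q(x)+\Delta(x,y)q(y)$ lies in $L^1(m)$ by \eqref{eq:flip}. For a suitable $t$,
\[
\Bigl|\int uq\,d\mu\Bigr|=\Bigl|\int u(q-tq_0)\,d\mu\Bigr|\leq D_w(q)=\|Lq\|_{L^1(m)}.
\]
By the Hahn--Banach theorem there is $\theta:G\to[-1,1]$ with $\int uq\,d\mu=\int\theta\,Lq\,dm$ for all bounded $q$. Put
\[
\psi(x,y)=a(x,y)\bigl(\theta(x,y)+\theta(y,x)\bigr).
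\]
This is a weighting with $|\psi|\leq c$. By \eqref{eq:flip}, $\int\theta\,Lq\,dm=\int q\,\Sigma\psi\,d\mu$. Since $q$ was arbitrary, $\Sigma\psi=u$ almost everywhere.
\end{proof}

\subsection{Rounding}\label{sec:rounding}

A point $f$ of a convex subset $K$ of a Banach space is \textit{strongly exposed} if some continuous linear functional $\ell$ attains its maximum over $K$ at $f$, and every sequence $g_n\in K$ with $\ell(g_n)\to\ell(f)$ converges to $f$ in norm. Such a point is extreme. By a theorem of Lindenstrauss \cite{lindenstrauss}, a weakly compact convex subset of a separable Banach space is the closed convex hull of its strongly exposed points.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix an edge measure $m$, and let $f_0\in K$ have values in $(0,1)$. The set $K$ is bounded and convex in $L^2(m)$. It is closed, since $G$ is locally finite and a norm convergent sequence has a subsequence converging almost everywhere. So $K$ is weakly compact, and both assertions follow once we show that every strongly exposed point of $K$ is $\{0,1\}$-valued almost everywhere.

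Suppose that $f$ is strongly exposed by $\ell$ and that $\supp(f)$ is not null. Take $\delta$ and $T$ from Lemma \ref{lem:extreme}, and take $s$ and $q_0$ from Lemma \ref{lem:repair} with $c=c_{f_0}$. Apply Lemma \ref{lem:forest} with $s/n$ in place of $s$, and multiply the result by $\delta/2$. We get weightings $\varphi_n$ which vanish outside $T$ and satisfy
\[
|\varphi_n|\leq\delta/2,\qquad|\Sigma\varphi_n|\leq s/n,\qquad\|\varphi_n\|_2\geq\tfrac{\delta}{4}\sqrt{m(T)}.
\]
The numbers $\lambda_n=\int q_0\,\Sigma\varphi_n\,d\mu$ tend to zero. If some $\lambda_{n_0}$ is nonzero, replace $\varphi_n$ by $\varphi_n-(\lambda_n/\lambda_{n_0})\varphi_{n_0}$ for $n>n_0$. In either case there are positive $\eta_n\to0$ such that, for large $n$,
\[
|\varphi_n|\leq c_f,\qquad|\Sigma\varphi_n|\leq\eta_ns,\qquad\int q_0\,\Sigma\varphi_n\,d\mu=0,
\]
and we still have $\liminf\|\varphi_n\|_2>0$.

Lemma \ref{lem:repair} gives weightings $\psi_n$ with $|\psi_n|\leq c_{f_0}$ and $\Sigma\psi_n=\Sigma\varphi_n/\eta_n$. Define
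\[
g_n^\pm=\frac{(f\pm\varphi_n)+\eta_n(f_0\mp\psi_n)}{1+\eta_n}.
\]
Both expressions in parentheses take values in $[0,1]$, and their errors cancel, so $g_n^\pm\in K$. The midpoint of $g_n^+$ and $g_n^-$ tends to $f$. Since $\ell(g_n^\pm)\leq\ell(f)$, it follows that $\ell(g_n^\pm)\to\ell(f)$, and hence $g_n^\pm\to f$ in norm. But
\[
g_n^+-g_n^-=\frac{2(\varphi_n-\eta_n\psi_n)}{1+\eta_n}
\]
does not tend to zero. This contradiction completes the proof.
\end{proof}

\section{The proof of Corollary \ref{cor:hall}}\label{sec:hall}

Let $X_0,X_1$ be the two sides and let $E=G\cap(X_0\times X_1)$. Since $\mu$ is atomless, the hypothesis gives $\mu(N(A))\geq\mu(A)$ for every set $A$ in one side. By invariance, $\int_A\deg\,d\mu\geq\mu(N(A))$. Applying this to two halves of $X_0$ shows that $M(E)>\frac12$. For $A\subseteq X$ put
\[
h(A)=M(\{(x,y)\in E:x\notin A,\ y\in A\})+\mu(A\cap X_0)-\mu(A\cap X_1).
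\]

\begin{lemma}\label{lem:cut}
We have $h\geq0$. If $h(A_n)\to0$, then $\mu(A_n)(1-\mu(A_n))\to0$.
\end{lemma}

\begin{proof}
With $P=X_0\setminus A$ and $Q=X_1\cap A$, we have
\[
h(A)=M(E\cap(P\times Q))+\tfrac12-\mu(P)-\mu(Q).
\]
The first term is at least $\mu(N(P)\cap Q)\geq\mu(N(P))+\mu(Q)-\frac12$. So $h(A)\geq\mu(N(P))-\mu(P)\geq0$, and likewise $h(A)\geq\mu(N(Q))-\mu(Q)$.

If $h(A_n)\to0$, it follows that every limit point of $(\mu(P_n),\mu(Q_n))$ lies in $\{0,\frac12\}^2$. Along a subsequence with limit $(0,0)$ or $(\frac12,\frac12)$, the values $h(A_n)$ would tend to $\frac12$ or to $M(E)-\frac12$, both of which are positive. In the other two cases, $\mu(A_n)=\frac12-\mu(P_n)+\mu(Q_n)$ tends to $0$ or $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hall}]
Since $h(A)+h(X\setminus A)=M(E\cap\partial A)$, Lemma \ref{lem:cut} shows that $G$ is strongly ergodic. It remains to find a fractional $1$-matching with values in $(0,1)$.

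For $D\subseteq E$ and bounded $p:X\to\mathbb R$, let
\[
J_D(p)=\int_E\bigl(1_D(x,y)+p(y)-p(x)\bigr)^+dM+\int_{X_0}p\,d\mu-\int_{X_1}p\,d\mu,
\]
where $t^+=\max(t,0)$. Then $J_D(p)\geq J_\emptyset(p)=\int_{\mathbb R}h(\{p>t\})\,dt\geq0$.

Suppose that $M(D)>0$. We claim that $\gamma=\inf_pJ_D(p)$ is positive. If $J_D(p_n)\to0$, then $J_\emptyset(p_n)\to0$. By Lemma \ref{lem:cut}, $h$ is bounded away from zero on sets with measure in $[\eta,1-\eta]$, for each $\eta>0$. So $p_n-\med(p_n)\to0$ in measure. By bounded convergence, $J_D(p_n)-J_\emptyset(p_n)\to M(D)$, a contradiction.

By invariance, $J_D(p)$ is the maximum over weightings $0\leq f\leq1$ of
\[
\int_Df\,dM-\int_{X_0}p\,(\Sigma f-1)\,d\mu+\int_{X_1}p\,(\Sigma f-1)\,d\mu.
\]
Restrict to $|p|\leq R$. Both variables then range over weakly compact convex subsets of $L^2$ spaces, so the minimax theorem gives a weighting $0\leq f_R\leq1$ with
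\[
\int_Df_R\,dM-R\,\|\Sigma f_R-1\|_{L^1(\mu)}\geq\gamma.
\]
A weak limit point of the $f_R$ as $R\to\infty$ is a fractional $1$-matching which is positive on a non-null part of $D$.

As $D$ was arbitrary, some countable convex combination $f_0$ of fractional $1$-matchings is positive almost everywhere. An edge on which $f_0=1$ is then an entire component. By ergodicity and $M(E)>\frac12$, such edges form a null set. Theorem \ref{th:main} now applies.
\end{proof}

\end{document}
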